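\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\s}{\mathbb{S}^{n-1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Optimal Brunn-Minkowski stability]{The Optimal Dimension Dependence in the Stability of the Brunn-Minkowski Inequality for Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For convex bodies in $\R^n$, the deficits in the Brunn-Minkowski and anisotropic isoperimetric inequalities control the square of the relative asymmetry, up to a constant depending on $n$. Harutyunyan conjectured that the best constant has order $n^2$. We prove this conjecture, with no symmetry assumption, and we find the sharp constant for small deficits in even dimensions. The proof combines a tangent-line bound, similar to the one behind Zhang's projection inequality, with a local logarithmic Brunn-Minkowski inequality, which we establish modulo translations for all centered convex bodies. We also obtain a bound of optimal order for every hyperplane projection of an isotropic convex body.
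\end{abstract}

\maketitle

\section{Introduction}

Two basic inequalities for a pair of convex bodies (compact, convex subsets of $\R^n$ with non-empty interior, where $n\geq 2$) are the Brunn-Minkowski inequality and the anisotropic isoperimetric inequality. Each is an equality exactly when the bodies are homothetic. This work determines how their stability depends on the dimension. We write $\vol_n$ for Lebesgue measure, $h_K(u)=\max_{x\in K}\langle x,u\rangle$ for the support function of a convex body $K$, and $S_K$ for its surface area measure on $\s$. We refer to Schneider \cite{Sch} for background.

\subsection{Stability of the Brunn-Minkowski inequality}
For convex bodies $K$ and $L$, the two inequalities say that the deficits
\[
\beta(K,L)=\frac{\vol_n(K+L)^{1/n}}{\vol_n(K)^{1/n}+\vol_n(L)^{1/n}}-1,\qquad
\iota(K,L)=\frac{\int_{\s}h_L\dd S_K}{n\,\vol_n(K)^{1-1/n}\,\vol_n(L)^{1/n}}-1
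\]
are non-negative. With $\lambda=(\vol_n(K)/\vol_n(L))^{1/n}$, the relative asymmetry and the relative size of the pair are
\[
A(K,L)=\min_{x\in\R^n}\frac{\vol_n\big(K\triangle(\lambda L+x)\big)}{\vol_n(K)},\qquad \sigma(K,L)=\max\{\lambda^n,\lambda^{-n}\}.
\]
Figalli, Maggi and Pratelli \cite{FMP09,FMP10} proved that
\begin{equation}\label{eq:FMP}
A(K,L)^2\leq C(n)\,\sigma(K,L)^{1/n}\beta(K,L)\quad\text{and}\quad A(K,L)^2\leq C(n)\,\iota(K,L),
\end{equation}
where $C(n)$ grows polynomially. Segal \cite{Seg} reduced the order of $C(n)$ to $n^7$, and Harutyunyan \cite{Har} to $n^6$. Kolesnikov and Milman \cite{KM} bounded it in terms of the Kannan-Lov\'asz-Simonovits constant. Since that constant is now known to be bounded \cite{BKL}, their estimate has order $n^5$. This is the best bound we know of for general convex bodies.

Boxes show that $C(n)$ has order at least $n^2$, and Harutyunyan \cite{Har} conjectured that $n^2$ is the true order in both inequalities. Segal \cite{Seg} had observed that this would follow from Dar's conjecture \cite{Dar}, which Xi and Leng \cite{XL} proved in the plane. Our main result confirms Harutyunyan's conjecture.

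\begin{theorem}\label{t:main}
Let $K,L\subset\R^n$ be convex bodies. Then
\[
A(K,L)^2\leq 32\,n^2\,\sigma(K,L)^{1/n}\beta(K,L)\quad\text{and}\quad A(K,L)^2\leq 16\,n^2\,\iota(K,L).
\]
The factors $32n^2$ and $16n^2$ cannot be replaced by numbers smaller than $8n(n-1)$ and $2n(n-1)$, respectively.
\end{theorem}

We do not prove Dar's conjecture, and we do not treat non-convex sets.

\subsection{The tangent-line bound}
A tangent-line bound appears in the proof of the higher-order Zhang projection inequality by Langharst, Mar\'in Sola and Ulivelli \cite{LMU}. They note that the covariogram is log-concave and that its derivative at the origin is an integral against a surface area measure. The tangent line of its logarithm therefore bounds it globally. For convex bodies, this bound is a case of
\begin{equation}\label{eq:tangent}
\log\vol_n(C)\leq\log\vol_n(M)+\frac{1}{\vol_n(M)}\int_{\s}(h_C-h_M)\dd S_M,
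\end{equation}
which is a form of Minkowski's first inequality. In that case $C$ is an intersection of translates of $M$.

We apply \eqref{eq:tangent} in the outward direction: $M$ is a Minkowski average of two bodies, and $C$ is their convex hull. First-order information at a single body $M$ then controls both of them, which gives the following stronger form of Theorem~\ref{t:main}.

\begin{theorem}\label{t:hull}
Let $K,L\subset\R^n$ be convex bodies of volume one, and set $\Delta=\log\vol_n\left(\frac{K+L}{2}\right)$. Then
\[
\min_{x\in\R^n}\log\vol_n\big(\conv(K\cup(L+x))\big)\leq\sqrt{2n\Delta}+2\Delta.
\]
If $n$ is even, the coefficient of $\sqrt{\Delta}$ is optimal.
\end{theorem}

\subsection{A local logarithmic Brunn-Minkowski inequality}
To use \eqref{eq:tangent}, we must bound the speed of the boundary along the path $K_t=(1-t)K+tL$ by the concavity of the volume. The next theorem does so.

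\begin{theorem}\label{t:local}
Let $K,L\subset\R^n$ be convex bodies, let $t\in[0,1]$, and let $b_t$ be the centroid of $K_t$. Then
\begin{equation}\label{eq:local}
\min_{v\in\R^n}\frac{1}{\vol_n(K_t)}\int_{\s}\frac{\big(h_L(u)-h_K(u)-\langle v,u\rangle\big)^2}{h_{K_t}(u)-\langle b_t,u\rangle}\dd S_{K_t}(u)\leq-\frac{\mathrm{d}^2}{\mathrm{d}t^2}\log\vol_n(K_t).
\end{equation}
\end{theorem}

For origin-symmetric bodies, $b_t=0$ and the minimum is attained at $v=0$. Then \eqref{eq:local} is the local form \cite{KM,Put} of the logarithmic Brunn-Minkowski conjecture of B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ}. A proof of that conjecture appears in the preprint \cite{OAI}, so we claim no novelty for the origin-symmetric case. The strategy of deducing stability from such a local inequality is due to Kolesnikov and Milman \cite{KM}. The point of Theorem~\ref{t:local} is that symmetry is not needed, once the origin is placed at the centroid and translations are factored out.

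As in \cite{LMU}, we work with log-concave functions in place of bodies. Our tools are the moment measures of Cordero-Erausquin and Klartag \cite{CEK}, the associated diffusion studied by Klartag \cite{Kla}, and Fathi's Stein kernel \cite{Fat}. Related computations were used by Chen and Klartag \cite{CK} and by Letwin \cite{Let}. Writing a function as the double divergence of a matrix field is a device from toric geometry \cite{Don}. We have not consulted the proof in \cite{OAI} and use no statement from it. We believe that it also rests on moment measures and a sum-of-squares estimate, and we therefore claim no priority for Proposition~\ref{p:bochner} below.

\subsection{Polar projection bodies}
The polar projection body $\Pi^\circ K$ is the unit ball of the norm
\[
\|\theta\|_{\Pi^\circ K}=\frac12\int_{\s}|\langle\theta,u\rangle|\dd S_K(u).
\]
For $\theta\in\s$, this norm is the volume of the projection of $K$ onto $\theta^\perp$. Zhang's inequality \cite{Zha} bounds the volume of $\Pi^\circ K$ from below. Our method gives a bound in each direction.

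\begin{theorem}\label{t:proj}
Let $K\subset\R^n$ be a convex body with centroid at the origin, and let $\Sigma$ be the covariance matrix of the uniform distribution on $K$. Then, for every $\theta\in\R^n$,
\begin{equation}\label{eq:LYZ}
\frac{1}{\vol_n(K)}\int_{\s}\frac{\langle\theta,u\rangle^2}{h_K(u)}\dd S_K(u)\leq\langle\Sigma^{-1}\theta,\theta\rangle.
\end{equation}
Consequently, $\|\theta\|_{\Pi^\circ K}\leq\frac{\sqrt n}{2}\,\vol_n(K)\,|\Sigma^{-1/2}\theta|$.
\end{theorem}

The left-hand side of \eqref{eq:LYZ} is the quadratic form of the ellipsoid of Lutwak, Yang and Zhang \cite{LYZ}. For a simplex it equals $\frac{n}{n+2}$ times the right-hand side. The main diagonal of the cube shows that the order $\sqrt n$ in the second assertion is optimal.

\medskip

The paper is organized as follows. Section~\ref{sec:prelim} collects the background. Section~\ref{sec:fun} proves the inequalities for log-concave functions. In Section~\ref{sec:bodies} we pass to convex bodies and prove Theorems~\ref{t:local} and~\ref{t:proj}. Section~\ref{sec:stab} contains the proofs of Theorems~\ref{t:hull} and~\ref{t:main}. Three technical proofs are deferred to the appendix.

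\section{Preliminaries}\label{sec:prelim}
The measure $S_K$ is translation invariant and weakly continuous in $K$, and it is not concentrated on a great subsphere. It satisfies
\begin{equation}\label{eq:basic}
\int_{\s}u\dd S_K(u)=0,\qquad\int_{\s}h_K\dd S_K=n\,\vol_n(K).
\end{equation}
The function $t\mapsto\vol_n(K_t)$ is a polynomial on $[0,1]$, and its coefficients depend continuously on $K$ and $L$. Its $n$th root, and hence its logarithm, is concave. Moreover,
\begin{equation}\label{eq:derivative}
\frac{\mathrm{d}}{\mathrm{d}t}\vol_n(K_t)=\int_{\s}(h_L-h_K)\dd S_{K_t}.
\end{equation}
All of this can be found in \cite{Sch}. The bound \eqref{eq:tangent} holds for any convex bodies $M$ and $C$: it says that the concave function $t\mapsto\log\vol_n((1-t)M+tC)$ lies, at $t=1$, below its tangent line at $t=0$. We also use Pr\'ekopa's theorem \cite{Pre}, that marginals of log-concave functions are log-concave.

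\subsection{The Stein kernel of a log-concave function}
We call a probability measure $\mu=e^{-V}\dd x$ on $\R^n$ \emph{regular} if its barycenter is the origin, $V$ is smooth, and $\kappa_1I\leq\nabla^2V\leq\kappa_2I$ for some $\kappa_1,\kappa_2>0$. We write $\E$ for integration against $\mu$. In computations with tensors, repeated indices are summed, and subscripts on $V$, $U$, $F$ and $\varphi$ denote partial derivatives.

For a smooth vector field $X$, set $\delta X=\operatorname{div}X-\langle\nabla V,X\rangle$. Then $\E[w\,\delta X]=-\E\langle\nabla w,X\rangle$ whenever $w$ or $X$ has compact support. Since $\partial_k\delta X=\delta(\partial_kX)-V_{jk}X^j$, two integrations by parts give
\begin{equation}\label{eq:bochner}
\E[\delta X\,\delta\tilde X]=\E\big[\partial_kX^j\,\partial_j\tilde X^k+V_{jk}X^j\tilde X^k\big]
\end{equation}
for every compactly supported smooth vector field $\tilde X$.

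The next lemma is the regular case of the theory in \cite{CEK,Kla,Fat}. For completeness, we prove it in the appendix.

\begin{lemma}\label{l:stein}
Let $\mu$ be regular. There is a smooth function $\varphi$ on $\R^n$ with $\kappa_1I\leq\nabla^2\varphi\leq\kappa_2I$ such that the matrix field $\tau=(\tau^{ij})=(\nabla^2\varphi)^{-1}$ satisfies
\begin{equation}\label{eq:stein}
\partial_j\tau^{ij}-V_j\tau^{ij}=-x^i,\qquad i=1,\dots,n.
\end{equation}
\end{lemma}

By \eqref{eq:stein}, the operator
\[
\cL w=\delta(\tau\nabla w)=\tr(\tau\nabla^2w)-\langle x,\nabla w\rangle
\]
is elliptic and symmetric with respect to $\mu$. As $\tau$ is bounded, a cutoff argument also gives
\begin{equation}\label{eq:stein2}
\E[x\,w]=\E[\tau\nabla w]\quad\text{for every smooth $w$ with bounded gradient.}
\end{equation}

\section{Inequalities for log-concave functions}\label{sec:fun}

\subsection{A fourth-order Bochner inequality}
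Let $\mu$ be regular. Given $U\in C_c^\infty(\R^n)$, define two matrix fields and a vector field by
\[
E=\tau\,\nabla^2U,\qquad W=\tau\,\nabla^2U\,\tau,\qquad Y^i=\partial_jW^{ij}-V_jW^{ij}.
\]
We write $E^k_i=\tau^{ka}U_{ai}$, and $DY=(\partial_kY^i)$ for the Jacobian matrix of $Y$.

\begin{proposition}\label{p:bochner}
We have $\delta Y=\cL(\cL+1)U$, and
\begin{equation}\label{eq:fourth}
\E(\delta Y)^2\geq\E\langle\nabla^2V\,Y,Y\rangle+\E\tr\big(\nabla^2V\,W\tau^{-1}W\big).
\end{equation}
\end{proposition}

\begin{proof}
Set $F=(\cL+1)U$. From \eqref{eq:stein} and $\partial_j\tau=-\tau(\partial_j\nabla^2\varphi)\tau$ we get
\[
Y^i=\tau^{bj}\partial_j(\tau^{ia}U_{ab})-x^b\tau^{ia}U_{ab}
=\tau^{ia}\big(\tau^{bj}U_{abj}-\varphi_{acj}\tau^{cd}U_{db}\tau^{bj}-x^bU_{ab}\big).
\]
The expression in the last parentheses is $F_a$. Thus $Y=\tau\nabla F$, and $\delta Y=\cL F$.

Furthermore, $\partial_kY^i=\tau^{ia}(F_{ak}-\varphi_{abk}Y^b)$. Hence $DY+E$ is the product of the positive definite matrix $\tau$ and a symmetric matrix, so $\tr\big((DY+E)^2\big)\geq0$. By \eqref{eq:bochner},
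\begin{equation}\label{eq:step}
\begin{split}
\E(\delta Y)^2-\E\langle\nabla^2V\,Y,Y\rangle&=\E\tr\big((DY)^2\big)\\
&\geq-2\,\E\tr(DY\,E)-\E\tr(E^2).
\end{split}
\end{equation}

Let $\mathcal V$ denote the last term in \eqref{eq:fourth}, and note that $EW=E^2\tau=W\tau^{-1}W$. We apply \eqref{eq:bochner} twice more, summing over $i$ each time. First take $X^j=W^{ij}$ and $\tilde X^k=E^k_i$. Then $\delta X=Y^i$, and we obtain
\begin{equation}\label{eq:first}
-\E\tr(DY\,E)=\mathcal V+\E\big[\partial_kW^{ij}\,\partial_jE^k_i\big].
\end{equation}
Next take $X^j=\tau^{ij}$ and $\tilde X^k=(E^2)^k_i$. Then $\delta X=-x^i$, and we obtain
\begin{equation}\label{eq:second}
\E\tr(E^2)=\mathcal V+\E\big[\partial_k\tau^{ij}\,\partial_j(E^2)^k_i\big].
\end{equation}
By \eqref{eq:first} and \eqref{eq:second}, the last line of \eqref{eq:step} equals $\mathcal V+\E G$, where
\[
G=2\,\partial_kW^{ij}\,\partial_jE^k_i-\partial_k\tau^{ij}\,\partial_j(E^2)^k_i.
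\]

It remains to show that $G\geq0$. This scalar is invariant under linear changes of coordinates. At a given point we may therefore assume that $\tau=I$ and $\nabla^2U=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$. At that point, with no summation,
\begin{align*}
\partial_kW^{ij}&=U_{ijk}-(\lambda_i+\lambda_j)\varphi_{ijk},&\partial_jE^k_i&=U_{ijk}-\lambda_i\varphi_{ijk},\\
\partial_k\tau^{ij}&=-\varphi_{ijk},&\partial_j(E^2)^k_i&=(\lambda_i+\lambda_k)(U_{ijk}-\lambda_i\varphi_{ijk}).
\end{align*}
Third derivatives are symmetric, so we may exchange $j$ and $k$ in the second part of $G$. Then we average over the exchange of $i$ and $j$. This gives
\begin{align*}
G&=\sum_{i,j,k}(U_{ijk}-\lambda_i\varphi_{ijk})\big(2U_{ijk}-(\lambda_i+\lambda_j)\varphi_{ijk}\big)\\
&=\frac12\sum_{i,j,k}\big(2U_{ijk}-(\lambda_i+\lambda_j)\varphi_{ijk}\big)^2\geq0.\qedhere
\end{align*}
\end{proof}

The following lemma identifies the functions to which Proposition~\ref{p:bochner} applies. Its proof is in the appendix.

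\begin{lemma}\label{l:dense}
Let $\mu$ be regular. Every function in $L^2(\mu)$ that is orthogonal to the affine functions is a limit in $L^2(\mu)$ of functions $\cL(\cL+1)U$ with $U\in C_c^\infty(\R^n)$.
\end{lemma}

\subsection{Functions associated with polytopes}
Fix distinct vectors $u_1,\dots,u_N\in\s$ that do not lie in a closed hemisphere, and a number $k\geq1$. For a convex function $\rho:\R\to\R$ and $h\in\R^N$, set
\[
f_h(x)=\exp\Big(-\sum_{j=1}^N\rho\big(\langle x,u_j\rangle-h_j\big)\Big),\qquad Z(h)=\int_{\R^n}f_h\dd x.
\]
Now $\E$ refers to the probability density $f_h/Z(h)$, whose barycenter and covariance matrix we denote by $b(h)$ and $\Sigma(h)$. We write $\rho_j',\rho_j'',\rho_j'''$ for the derivatives of $\rho$ at $\langle x,u_j\rangle-h_j$, and define
\[
\alpha_j=\E\rho_j'',\qquad\gamma_j=\E\big[\langle x-b(h),u_j\rangle\rho_j'\big],\qquad\omega_j=\frac{\alpha_j^2}{\alpha_j+k^2\gamma_j}.
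\]
For $a\in\R^N$, let $\partial_a$ be the derivative with respect to $h$ in the direction $a$.

\begin{proposition}\label{p:ridge}
Suppose that $\rho$ is smooth, $0<\inf\rho''\leq\sup\rho''<\infty$, and $|\rho'''|\leq k\rho''$. Then, for all $h,a\in\R^N$ and $\theta\in\R^n$,
\begin{align}
\min_{v\in\R^n}\sum_{j=1}^N\omega_j\big(a_j-\langle v,u_j\rangle\big)^2&\leq-\partial_a^2\log Z(h),\label{eq:ridgeA}\\
\sum_{j=1}^N\omega_j\langle\theta,u_j\rangle^2&\leq\langle\Sigma(h)^{-1}\theta,\theta\rangle.\label{eq:ridgeB}
\end{align}
\end{proposition}

\begin{proof}
Adding the vector $(\langle v,u_j\rangle)_j$ to $h$ translates $f_h$ by $v$. This leaves $Z$, $\Sigma$ and the $\omega_j$ unchanged, and adds $v$ to $b$. It therefore suffices to prove that
\begin{equation}\label{eq:unified}
\sum_j\omega_ja_j^2\leq-\partial_a^2\log Z+\langle\Sigma^{-1}\partial_ab,\partial_ab\rangle\quad\text{for all }a\in\R^N.
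\end{equation}
Indeed, the choice $a_j=\langle\theta,u_j\rangle$ gives \eqref{eq:ridgeB}. Replacing $a_j$ by $a_j-\langle v,u_j\rangle$ with $v=\partial_ab$ gives \eqref{eq:ridgeA}.

By the same invariance we may assume that $b(h)=0$. The measure with density $f_h/Z(h)$ is then regular, with $\nabla^2V=\sum_j\rho_j''\,u_j\otimes u_j$. By \eqref{eq:stein2},
\begin{equation}\label{eq:gamma}
\gamma_j=\E\big[\rho_j''\,\langle\tau u_j,u_j\rangle\big]>0.
\end{equation}
Let $\xi=\partial_a\log f_h=\sum_ja_j\rho_j'$. Differentiation under the integral sign gives
\[
\partial_a^2\log Z=\Var\xi-\sum_j\alpha_ja_j^2,\qquad\partial_ab=\E[\xi\,x].
\]
Let $\xi^\perp$ be the component of $\xi$ orthogonal to the affine functions, so that $\E(\xi^\perp)^2=\Var\xi-\langle\Sigma^{-1}\partial_ab,\partial_ab\rangle$. Then \eqref{eq:unified} is equivalent to
\begin{equation}\label{eq:goal}
\E(\xi^\perp)^2\leq\sum_jc_ja_j^2,\qquad\text{where}\quad c_j=\alpha_j-\omega_j=\Big(\frac1{\alpha_j}+\frac1{k^2\gamma_j}\Big)^{-1}.
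\end{equation}

Take $U\in C_c^\infty(\R^n)$, let $W$ and $Y$ be as in Proposition~\ref{p:bochner}, and put $\eta=\delta Y$. Integrating by parts once, and then a second time, we find
\[
m_j:=\E[\rho_j'\eta]=-\E\big[\rho_j''\langle Y,u_j\rangle\big]=\E\big[\rho_j'''\langle Wu_j,u_j\rangle\big].
\]
We apply the Cauchy-Schwarz inequality to each of the last two expressions. For the second one we use $|\rho_j'''|\leq k\rho_j''$, the identity \eqref{eq:gamma}, and
\[
\langle Wu_j,u_j\rangle^2\leq\langle\tau u_j,u_j\rangle\,\langle W\tau^{-1}Wu_j,u_j\rangle.
\]
The results are
\[
\frac{m_j^2}{\alpha_j}\leq\E\big[\rho_j''\langle Y,u_j\rangle^2\big],\qquad\frac{m_j^2}{k^2\gamma_j}\leq\E\big[\rho_j''\langle W\tau^{-1}Wu_j,u_j\rangle\big].
\]
Summing over $j$ and using \eqref{eq:fourth}, we get $\sum_jm_j^2/c_j\leq\E\eta^2$. Therefore
\[
(\E[\xi\eta])^2=\Big(\sum_ja_jm_j\Big)^2\leq\Big(\sum_jc_ja_j^2\Big)\,\E\eta^2.
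\]
By Lemma~\ref{l:dense} we may let $\eta\to\xi^\perp$ in $L^2(\mu)$, and \eqref{eq:goal} follows.
\end{proof}

An approximation, carried out in the appendix, removes the bounds on $\rho''$ in the case that we need.

\begin{corollary}\label{c:exp}
The inequalities \eqref{eq:ridgeA} and \eqref{eq:ridgeB} hold for $\rho(s)=e^{ks}$.
\end{corollary}

\section{The local inequalities for convex bodies}\label{sec:bodies}
From now on $\rho(s)=e^{ks}$, and a superscript $(k)$ records the dependence on $k$. Set
\[
P(h)=\{x\in\R^n:\langle x,u_j\rangle\leq h_j\text{ for }j=1,\dots,N\}.
\]

\begin{lemma}\label{l:limit}
Suppose that $P=P(h)$ is a convex body with a facet $F_j$ of outer normal $u_j$ for each $j$, and let $b$ be its centroid. As $k\to\infty$, the quantities $Z^{(k)}(h)$, $b^{(k)}(h)$ and $\Sigma^{(k)}(h)$ converge to the volume, the centroid and the covariance matrix of $P$. Moreover,
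\[
\liminf_{k\to\infty}\omega_j^{(k)}\geq\frac{\vol_{n-1}(F_j)}{\vol_n(P)\,\big(h_j-\langle b,u_j\rangle\big)}.
\]
\end{lemma}

\begin{proof}
The functions $f_h^{(k)}$ converge almost everywhere to the indicator of $P$. Since $e^{ks}\geq s$, they are bounded by $\exp(-\max_j(\langle x,u_j\rangle-h_j))$, which decays exponentially. Dominated convergence gives the first assertion. It also gives $Z^{(k)}\to\vol_n(P(\cdot))$ pointwise near $h$.

By Pr\'ekopa's theorem, $\log Z^{(k)}$ is concave. The partial derivative of $\vol_n(P(\cdot))$ in the $j$th variable exists at $h$ and equals $\vol_{n-1}(F_j)$. Derivatives of convergent concave functions converge wherever the limit is differentiable, so
\[
p_j^{(k)}:=\E\rho_j'=\frac{\partial}{\partial h_j}\log Z^{(k)}(h)\longrightarrow\frac{\vol_{n-1}(F_j)}{\vol_n(P)}.
\]
With $z_j=k(\langle x,u_j\rangle-h_j)$, we have
\[
\alpha_j^{(k)}=k\,p_j^{(k)},\qquad\gamma_j^{(k)}=\big(h_j-\langle b^{(k)},u_j\rangle\big)\,p_j^{(k)}+\E[z_je^{z_j}].
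\]
The function $z_je^{z_j}$ is non-positive on $P$. Everywhere, it is at most $C\exp(e^{z_j}/2)\leq C(f_h^{(k)})^{-1/2}$ for an absolute constant $C$. Hence
\[
\E[z_je^{z_j}]\leq\frac{C}{Z^{(k)}(h)}\int_{\R^n\setminus P}\big(f_h^{(k)}\big)^{1/2}\dd x\longrightarrow0.
\]
The claim follows, because $\omega_j^{(k)}=(p_j^{(k)})^2/\big(k^{-1}p_j^{(k)}+\gamma_j^{(k)}\big)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local}]
Denote the left-hand side of \eqref{eq:local} by $Q(t)$, and set $\ell(t)=\log\vol_n(K_t)$. The number $Q(t)$ is the minimum of a quadratic polynomial in $v$ with positive definite leading part, and the coefficients of this polynomial are continuous in $(K,L,t)$. Thus $Q(t)$ is continuous in $(K,L,t)$, and so is $\ell''(t)$. We may therefore assume that $K$ and $L$ are polytopes and that $0<t<1$.

Let $u_1,\dots,u_N$ be the facet normals of $K+L$. These are exactly the facet normals of $K_t$ for each $t\in(0,1)$. Hence $K_t=P(h+ta)$, where $h_j=h_K(u_j)$ and $a_j=h_L(u_j)-h_K(u_j)$.

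Set $\ell_k(t)=\log Z^{(k)}(h+ta)$, and let $Q_k(t)$ be the left-hand side of \eqref{eq:ridgeA} at $h+ta$. Corollary~\ref{c:exp} says that $0\leq Q_k\leq-\ell_k''$. The concave functions $\ell_k$ converge to $\ell$ pointwise on $(0,1)$, hence locally uniformly. The minimum in \eqref{eq:ridgeA} is non-decreasing and $1$-homogeneous in the weights, so Lemma~\ref{l:limit} gives $\liminf_kQ_k\geq Q$. For every non-negative $\zeta\in C_c^\infty((0,1))$, Fatou's lemma now yields
\[
\int_0^1\zeta\,Q\dd t\leq\liminf_{k\to\infty}\Big(-\int_0^1\zeta''\ell_k\dd t\Big)=-\int_0^1\zeta\,\ell''\dd t.
\]
Since $Q$ and $\ell''$ are continuous, $Q\leq-\ell''$ on $(0,1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:proj}]
For a polytope, \eqref{eq:LYZ} follows from Corollary~\ref{c:exp} and Lemma~\ref{l:limit} by letting $k\to\infty$ in \eqref{eq:ridgeB}. The general case follows by approximating $K$ with polytopes whose centroid is the origin. Finally, by the Cauchy-Schwarz inequality and \eqref{eq:basic},
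\[
4\,\|\theta\|_{\Pi^\circ K}^2\leq n\,\vol_n(K)\int_{\s}\frac{\langle\theta,u\rangle^2}{h_K(u)}\dd S_K(u)\leq n\,\vol_n(K)^2\langle\Sigma^{-1}\theta,\theta\rangle.\qedhere
\]
\end{proof}

\section{The stability inequalities}\label{sec:stab}
We now turn Theorem~\ref{t:local} into a global statement by means of the tangent-line bound. The optimality claims are checked at the end of the section.

\begin{proof}[Proof of the inequality in Theorem~\ref{t:hull}]
Let $H$ be the minimum to be estimated, and let $\ell(t)=\log\vol_n(K_t)$. Then $\ell$ is concave, $\ell(0)=\ell(1)=0$, and $\ell(1/2)=\Delta$.

Fix $t\in(0,1)$ and let $v$ attain the minimum in \eqref{eq:local}. Set
\[
M=(1-t)K+t(L-v),\qquad C=\conv\big(K\cup(L-v)\big),\qquad q=h_{L-v}-h_K.
\]
The body $M$ is a translate of $K_t$, and
\[
h_C-h_M=\max\{-tq,(1-t)q\}=\tfrac12|q|+\big(\tfrac12-t\big)q.
\]
By \eqref{eq:basic} and \eqref{eq:derivative}, $\int q\dd S_M=\vol_n(M)\,\ell'(t)$. By \eqref{eq:basic}, the denominator in \eqref{eq:local} has integral $n\,\vol_n(M)$ against $S_M$. The Cauchy-Schwarz inequality and Theorem~\ref{t:local} therefore give
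\[
\frac{1}{\vol_n(M)}\int_{\s}|q|\dd S_M\leq\sqrt{-n\,\ell''(t)}.
\]
Inserting these facts into \eqref{eq:tangent}, we obtain
\begin{equation}\label{eq:pointwise}
H\leq\ell(t)+\big(\tfrac12-t\big)\ell'(t)+\tfrac12\sqrt{-n\,\ell''(t)},\qquad0<t<1.
\end{equation}

We average \eqref{eq:pointwise} against the probability density $w(t)=4\min\{t,1-t\}$. For $t\leq1/2$, concavity gives $t\,\ell'(t)\leq\ell(t)$, and hence
\[
w(t)\big(\ell(t)+(\tfrac12-t)\ell'(t)\big)\leq2\,\ell(t).
\]
The same bound holds for $t\geq1/2$ by symmetry. Concavity also gives $\int_0^1\ell\dd t\leq\Delta$. Finally, integration by parts shows that $-\int_0^1w\,\ell''\dd t=8\Delta$. By Jensen's inequality for the square root,
\[
H\leq2\Delta+\tfrac12\sqrt{8n\Delta}=2\Delta+\sqrt{2n\Delta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the inequalities in Theorem~\ref{t:main}]
Let $K'$ and $L'$ be the dilates of $K$ and $L$ of volume one. Set
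\[
A=A(K,L)=A(K',L'),\qquad\beta_0=\beta(K',L'),\qquad y=n\sqrt{2\beta_0}.
\]
For the pair $K',L'$ we have $\Delta=n\log(1+\beta_0)\leq n\beta_0$. Since $n\geq2$, it follows that $\sqrt{2n\Delta}+2\Delta\leq y+y^2/2$. For every $x\in\R^n$,
\[
\vol_n\big(K'\triangle(L'+x)\big)=2\big(\vol_n(K'\cup(L'+x))-1\big).
\]
Theorem~\ref{t:hull} thus yields
\begin{equation}\label{eq:Ay}
A\leq2\big(e^{y+y^2/2}-1\big).
\end{equation}
The right-hand side is convex in $y$, vanishes at $y=0$, and is less than $2$ at $y=1/2$. So $A\leq4y$ when $y\leq1/2$. When $y\geq1/2$, the same bound holds because $A\leq2$. Hence
\begin{equation}\label{eq:equalvol}
A^2\leq32\,n^2\beta_0.
\end{equation}

The function $g(t)=\vol_n((1-t)K'+tL')^{1/n}-1$ is concave and vanishes at $0$ and $1$, and $g(1/2)=\beta_0$. By homogeneity, $\beta(K,L)=g(t_0)$ for some $t_0$ with $\min\{t_0,1-t_0\}=(1+\sigma(K,L)^{1/n})^{-1}$. Concavity gives
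\[
\beta(K,L)\geq2\min\{t_0,1-t_0\}\,\beta_0\geq\sigma(K,L)^{-1/n}\beta_0.
\]
Similarly, \eqref{eq:basic} and \eqref{eq:derivative} give $\iota(K,L)=g'(0)\geq2\beta_0$. Both inequalities now follow from \eqref{eq:equalvol}.
\end{proof}

\begin{proof}[Optimality in Theorems~\ref{t:main} and~\ref{t:hull}]
Let $m=\lfloor n/2\rfloor$ and $\varepsilon>0$. Consider the boxes of volume one
\begin{align*}
K&=[0,e^{\varepsilon}]^m\times[0,e^{-\varepsilon}]^m\times[0,1]^{n-2m},\\
L&=[0,e^{-\varepsilon}]^m\times[0,e^{\varepsilon}]^m\times[0,1]^{n-2m}.
\end{align*}
The maximum over $x$ of $\vol_n(K\cap(L+x))$ is $e^{-2m\varepsilon}$. As $\varepsilon\to0$,
\begin{gather*}
A(K,L)=2(1-e^{-2m\varepsilon})\sim4m\varepsilon,\qquad\Delta=2m\log\cosh\varepsilon\sim m\varepsilon^2,\\
\beta(K,L)\sim\frac{m\varepsilon^2}{n},\qquad\iota(K,L)=\frac{2m}{n}(\cosh2\varepsilon-1)\sim\frac{4m\varepsilon^2}{n}.
\end{gather*}
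Thus $A^2/\beta\to16mn\geq8n(n-1)$ and $A^2/\iota\to4mn\geq2n(n-1)$.

If $n=2m$, the minimum in Theorem~\ref{t:hull} is at least $\log(2-e^{-n\varepsilon})\sim n\varepsilon$, while $\sqrt{2n\Delta}\sim n\varepsilon$.
\end{proof}

\begin{remark}
For bodies of equal volume, \eqref{eq:Ay} gives $A(K,L)^2\leq(8+o(1))\,n^2\beta(K,L)$ as $n^2\beta(K,L)\to0$. The boxes above show that the constant $8$ is sharp in every even dimension.
\end{remark}

\appendix
\section{Some technical proofs}

We use Caffarelli's contraction theorem \cite{Caf00} in the following form; see \cite{Kol}. Let $e^{-V_0}$ and $e^{-V_1}$ be probability densities on $\R^n$, and let $\alpha,\alpha'>0$. If $\frac{\alpha}{2}|x|^2-V_0$ and $V_1-\frac{\alpha'}{2}|x|^2$ are convex, then the Brenier map from $e^{-V_0}$ to $e^{-V_1}$ is $\sqrt{\alpha/\alpha'}$-Lipschitz. Potentials that are merely $C^{1,1}$ are covered by mollification.

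\begin{proof}[Proof of Lemma~\ref{l:stein}]
Let $\mathcal C$ be the set of $C^1$ functions $\psi$ on $\R^n$ such that $\psi(0)=0$, $\nabla\psi(0)=0$, and both $\psi-\frac{|y|^2}{2\kappa_2}$ and $\frac{|y|^2}{2\kappa_1}-\psi$ are convex. This is a compact, convex subset of $C^1_{\mathrm{loc}}(\R^n)$.

For $\psi\in\mathcal C$, let $\nu_\psi$ be the probability measure with density proportional to $e^{-\psi}$, and let $\nabla\Psi$ be the Brenier map from $\nu_\psi$ to $\mu$. By Caffarelli's theorem, $\nabla\Psi$ is $\kappa_1^{-1}$-Lipschitz and its inverse is $\kappa_2$-Lipschitz. If $y_\psi$ is the minimum point of $\Psi$, then
\[
T\psi=\Psi(\cdot+y_\psi)-\Psi(y_\psi)
\]
belongs to $\mathcal C$.

The map $T$ is continuous. Indeed, the maps $\nabla\Psi$ are uniformly bi-Lipschitz, and they are bounded at the origin because $\int\nabla\Psi\dd\nu_\psi=0$. Along a convergent sequence in $\mathcal C$, every subsequential limit of these maps is the Brenier map of the limiting measure, which is unique.

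By the Schauder-Tychonoff theorem, $T$ has a fixed point $\psi$. The map $\nabla\psi(\cdot-y_\psi)$ then pushes $\nu_\psi$ forward to $\mu$. Both $\nabla\psi(\cdot-y_\psi)$ and $\nabla\psi$ have mean zero under $\nu_\psi$, whereas
\[
\langle\nabla\psi(y)-\nabla\psi(y-y_\psi),y_\psi\rangle\geq|y_\psi|^2/\kappa_2\quad\text{for all }y.
\]
Hence $y_\psi=0$, and $\psi$ solves $\det\nabla^2\psi=c\,e^{V(\nabla\psi)-\psi}$ for some $c>0$. The function $\psi$ is strictly convex, and the right-hand side is positive and locally Lipschitz. Caffarelli's interior $C^{2,\alpha}$ estimate \cite{Caf90} and Schauder theory show that $\psi$ is smooth.

The Legendre transform $\varphi$ of $\psi$ satisfies the stated Hessian bounds, and
\[
\log\det\nabla^2\varphi=\langle x,\nabla\varphi\rangle-\varphi-V-\log c.
\]
Differentiating gives $\tau^{bj}\varphi_{abj}=x^b\varphi_{ab}-V_a$. Therefore
\[
\partial_j\tau^{ij}=-\tau^{ia}\varphi_{abj}\tau^{bj}=\tau^{ia}V_a-x^i.\qedhere
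\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:dense}]
Let $w\in L^2(\mu)$ be orthogonal to $\cL(\cL+1)U$ for all $U\in C_c^\infty(\R^n)$. We must show that $w$ is affine. By elliptic regularity, $w$ is smooth, and $p=\cL w$ satisfies $\cL p=-p$.

Write $\Gamma(g,g')=\langle\tau\nabla g,\nabla g'\rangle$ and $\Gamma(g)=\Gamma(g,g)$. Fix a smooth, compactly supported function $\chi_1$ with $0\leq\chi_1\leq1$ that equals one near the origin, and set $\chi=\chi_1(\cdot/R)$ for $R\geq1$. Since $\tau$ is bounded,
\[
\Gamma(\chi)\leq C/R^2,\qquad|\cL\chi|\leq C,
\]
where constants $C$ do not depend on $R$. For smooth $g$ and $\zeta\in C_c^\infty(\R^n)$, integration by parts gives
\begin{equation}\label{eq:cacc}
\E[\zeta^2\Gamma(g)]\leq-2\,\E[\zeta^2g\,\cL g]+4\,\E[g^2\Gamma(\zeta)].
\end{equation}
Taking $g=p$ and $\zeta=\chi^3$, we get $\E[\chi^6\Gamma(p)]\leq C\,\E[\chi^4p^2]$. We also have $|\cL(\chi^4p)|\leq C\big(\chi^2|p|+\chi^3\Gamma(p)^{1/2}\big)$. Thus
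\[
\E[\chi^4p^2]=\E[w\,\cL(\chi^4p)]\leq C\,(\E w^2)^{1/2}\big(\E[\chi^4p^2]\big)^{1/2},
\]
and letting $R\to\infty$ shows that $p\in L^2(\mu)$.

Now \eqref{eq:cacc} with $g=w$ and $\zeta=\chi$ gives $\E\Gamma(w)<\infty$. Consequently, $U_R=\chi w$ satisfies $U_R\to w$ and
\[
\cL U_R=\chi p+2\Gamma(\chi,w)+w\,\cL\chi\longrightarrow p\quad\text{in }L^2(\mu).
\]
Passing to the limit in $\E[p\,\cL U_R]=-\E[p\,U_R]$, we obtain $\E[p(p+w)]=0$.

On the other hand, the first assertion of Proposition~\ref{p:bochner} and two integrations by parts give
\[
\E\big[\cL U_R\,(\cL U_R+U_R)\big]=\E\big[U_R\,\cL(\cL+1)U_R\big]=\E\tr\big((\tau\nabla^2U_R)^2\big).
\]
The left-hand side tends to $\E[p(p+w)]=0$. The last integrand is non-negative, and $U_R=w$ on balls that exhaust $\R^n$. Hence $\nabla^2w=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:exp}]
For $0<\varepsilon\leq1$, define
\[
r_\varepsilon(s)=\int_{-\infty}^s(s-s')\,\frac{k^2e^{ks'}}{1+\varepsilon e^{ks'}}\dd s',\qquad\rho_\varepsilon(s)=r_\varepsilon(s)+\frac{\varepsilon s^2}{2}.
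\]
Then $0\leq r_\varepsilon'''\leq k\,r_\varepsilon''$, so $\rho_\varepsilon$ satisfies the hypotheses of Proposition~\ref{p:ridge}. As $\varepsilon\to0$, the function $\rho_\varepsilon$ and its first two derivatives converge pointwise to those of $e^{ks}$. Integrating from $-\infty$, we also get $0\leq r_\varepsilon''\leq k\,r_\varepsilon'\leq k^2r_\varepsilon$.

Let $V_\varepsilon=\sum_j\rho_\varepsilon(\langle x,u_j\rangle-h_j)$. Since $\rho_\varepsilon\geq r_1$ and the $u_j$ do not lie in a closed hemisphere, $V_\varepsilon\geq c|x|-C$ with $c,C>0$ independent of $\varepsilon$. Every quantity in \eqref{eq:ridgeA} and \eqref{eq:ridgeB}, including
\[
\partial_a^2\log Z=\Var\Big(\sum_ja_j\rho_j'\Big)-\sum_j\alpha_ja_j^2,
\]
is a continuous function of integrals whose integrands are bounded by $C(1+|x|^2)(1+V_\varepsilon)^2e^{-V_\varepsilon}$. Dominated convergence completes the proof.
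\end{proof}

\begin{thebibliography}{99}

\bibitem{BKL} P. Bizeul, B. Klartag and J. Lehec, Presenting a proof of the Kannan-Lov\'asz-Simonovits conjecture, arXiv:2610.05474 (2026).

\bibitem{BLYZ} K. J. B\"or\"oczky, E. Lutwak, D. Yang and G. Zhang, The log-Brunn-Minkowski inequality, \emph{Adv. Math.} 231 (2012), 1974--1997.

\bibitem{Caf90} L. A. Caffarelli, Interior $W^{2,p}$ estimates for solutions of the Monge-Amp\`ere equation, \emph{Ann. of Math.} 131 (1990), 135--150.

\bibitem{Caf00} L. A. Caffarelli, Monotonicity properties of optimal transportation and the FKG and related inequalities, \emph{Comm. Math. Phys.} 214 (2000), 547--563; erratum, 225 (2002), 449--450.

\bibitem{CK} Y. Chen and B. Klartag, Digesting the proof of the sharp thin-shell inequality, arXiv:2607.23307 (2026).

\bibitem{CEK} D. Cordero-Erausquin and B. Klartag, Moment measures, \emph{J. Funct. Anal.} 268 (2015), 3834--3866.

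\bibitem{Dar} S. Dar, A Brunn-Minkowski-type inequality, \emph{Geom. Dedicata} 77 (1999), 1--9.

\bibitem{Don} S. K. Donaldson, Scalar curvature and stability of toric varieties, \emph{J. Differential Geom.} 62 (2002), 289--349.

\bibitem{Fat} M. Fathi, Stein kernels and moment maps, \emph{Ann. Probab.} 47 (2019), 2172--2185.

\bibitem{FMP09} A. Figalli, F. Maggi and A. Pratelli, A refined Brunn-Minkowski inequality for convex sets, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009), 2511--2519.

\bibitem{FMP10} A. Figalli, F. Maggi and A. Pratelli, A mass transportation approach to quantitative isoperimetric inequalities, \emph{Invent. Math.} 182 (2010), 167--211.

\bibitem{Har} D. Harutyunyan, Quantitative anisotropic isoperimetric and Brunn-Minkowski inequalities for convex sets with improved defect estimates, \emph{ESAIM Control Optim. Calc. Var.} 24 (2018), 479--494.

\bibitem{Kla} B. Klartag, Logarithmically-concave moment measures I, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2116, Springer, 2014, 231--260.

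\bibitem{Kol} A. V. Kolesnikov, Mass transportation and contractions, arXiv:1103.1479 (2011).

\bibitem{KM} A. V. Kolesnikov and E. Milman, Local $L^p$-Brunn-Minkowski inequalities for $p<1$, \emph{Mem. Amer. Math. Soc.} 277 (2022), no. 1360.

\bibitem{LMU} D. Langharst, F. Mar\'in Sola and J. Ulivelli, Higher-order reverse isoperimetric inequalities for log-concave functions, arXiv:2403.05712 (2024).

\bibitem{Let} B. Letwin, The KLS constant is $O(\log^{1/4}n)$, arXiv:2607.24164 (2026).

\bibitem{LYZ} E. Lutwak, D. Yang and G. Zhang, A new ellipsoid associated with convex bodies, \emph{Duke Math. J.} 104 (2000), 375--390.

\bibitem{OAI} OpenAI, The logarithmic Brunn--Minkowski conjecture, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{Pre} A. Pr\'ekopa, On logarithmic concave measures and functions, \emph{Acta Sci. Math. (Szeged)} 34 (1973), 335--343.

\bibitem{Put} E. Putterman, Equivalence of the local and global versions of the $L^p$-Brunn-Minkowski inequality, \emph{J. Funct. Anal.} 280 (2021), 108956.

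\bibitem{Sch} R. Schneider, \emph{Convex Bodies: The Brunn-Minkowski Theory}, second edition, Cambridge University Press, 2014.

\bibitem{Seg} A. Segal, Remark on stability of Brunn-Minkowski and isoperimetric inequalities for convex bodies, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2050, Springer, 2012, 381--391.

\bibitem{XL} D. Xi and G. Leng, Dar's conjecture and the log-Brunn-Minkowski inequality, \emph{J. Differential Geom.} 103 (2016), 145--189.

\bibitem{Zha} G. Zhang, Restricted chord projection and affine inequalities, \emph{Geom. Dedicata} 39 (1991), 213--222.

\end{thebibliography}

\end{document}
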